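\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\bS}{\mathbb S}
\newcommand{\cM}{\mathcal M}\newcommand{\cZ}{\mathcal Z}\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}\newcommand{\cP}{\mathcal P}\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}\newcommand{\vth}{\vartheta}\newcommand{\mi}{\mathrm i}
\newcommand{\id}{\mathrm{id}}\newcommand{\smin}{\sigma_{\min}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

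\begin{document}

\title{Universal dynamics in the Kuramoto oscillator:\\
resonant clusters, chaotic attractors,\\ and arbitrary connection graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The classical Kuramoto model
\[
\dot\vth_j=\omega_j+\tfrac KN\sum_{k=1}^N\sin(\vth_k-\vth_j)
\]
couples $N$ oscillators, all-to-all, through a single sine and a single constant. For identical frequencies, Dai, Fiedler and L\'opez-Nieto have shown that it is Morse--Smale at positive order parameter, and have determined its connection graph. We ask which global dynamics the frequencies $\omega_j$ can produce when they differ.

\smallskip\noindent
Up to one fast rotation, they can produce any. Let $X$ be a smooth vector field on a closed manifold $M$. For every sufficiently large $N$, and for an open set of frequencies, the model modulo phase shifts has a normally attracting invariant manifold $M\times\bS^1$. The flow on it is as close to $X$ along $M$ as we please, in $C^r$ and after a rescaling of time. In particular, there are robust chaotic attractors with arbitrarily many positive Lyapunov exponents. Moreover, the connection graph of every Morse--Smale gradient flow occurs among the periodic orbits.

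\smallskip\noindent
The same dynamics also occur, on unstable invariant manifolds near zero order parameter, for fixed $N$ and frequencies arbitrarily close to identical ones. The proofs are based on resonances among clusters whose frequencies form arithmetic progressions.
\end{abstract}

\tableofcontents

\section{Introduction}\label{Int}

\subsection{The classical Kuramoto model}\label{Kur}

Kuramoto's model \cite{Kur75,Kur84} is the standard description of synchronization in a population of oscillators. We include the phase lag $\beta$ of Sakaguchi and Kuramoto \cite{SaKu86} and write
\begin{equation}\label{kur}
\dot\vth_j=\omega_j+\tfrac KN\sum_{k=1}^N\sin(\vth_k-\vth_j+\beta),\qquad j=1,\dots,N .
\end{equation}
The \emph{classical model} is the case $\beta=0$. Any $K>0$ can be normalized to $K=1$ by a rescaling of time and frequencies. The flow on $\T^N=\R^N/2\pi\Z^N$ commutes with the phase shifts along $\mathbf 1=(1,\dots,1)$. It therefore induces a flow on the quotient torus $\T^{N-1}$. Coherence is measured by the \emph{order parameter} $R=|\frac1N\sum_k e^{\mi\vth_k}|$.

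Rigorous global descriptions of the classical model, at finite $N$, have mostly concerned simple dynamics. For identical frequencies it is a gradient flow. Dai, Fiedler and L\'opez-Nieto \cite{DFL25} prove that its heteroclinic orbits in $\{R>0\}$ are automatically transverse, and they identify the connection graph with a lattice of index sets. By structural stability, this picture survives small detuning of the frequencies. Burns et al.\ \cite{BMPRS26} give a related description, and also study the equilibrium set $\{R=0\}$. For nonidentical frequencies, Ha and Ryoo \cite{HaRy20} show that almost every solution phase-locks, provided that $K>1.6\,N\max_{j,k}|\omega_j-\omega_k|$.

At weaker coupling, simulations show chaos; see Popovych, Maistrenko and Tass \cite{PMT05}. We know of no earlier proof of a chaotic \emph{attractor} in \eqref{kur}. Nor has it been clear what a general global theory should look like. The model offers no network structure and no higher harmonics to choose from. Each oscillator obeys a scalar equation, all are driven by the same mean field, and for $\beta=0$ the flow is a gradient flow on the covering space. One might hope that such rigidity confines the dynamics to a recognizable class.

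We show that it does not. Every smooth flow occurs, with arbitrary accuracy, on an attracting invariant manifold of \eqref{kur}. Only the number of oscillators and their frequencies have to be chosen.

\subsection{Clusters}\label{Clu}

Partition the oscillators into \emph{clusters} of sizes $N_j$, labeled by $j$ in a finite set $S$. Suppose that all members of cluster $j$ have the same frequency, which we again call $\omega_j$. The states in which they also share a phase $x_j$ form an invariant \emph{cluster torus} $\T^S$. On it,
\begin{equation}\label{clu}
\dot x_j=\omega_j+\sum_{k\in S}a_k\sin(x_k-x_j+\beta),\qquad j\in S,
\end{equation}
with \emph{weights} $a_k=KN_k/N$. We call \eqref{clu} a \emph{cluster system}, and admit arbitrary real weights $a_k>0$.

The normal space of the cluster torus is spanned by the vectors which are supported on a single cluster and have zero sum. Linearization of \eqref{kur} shows that such a vector $\xi$, supported on cluster $j$, evolves by
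\begin{equation}\label{rho}
\dot\xi=\rho_j(x)\,\xi,\qquad \rho_j(x):=-\sum_{k\in S}a_k\cos(x_k-x_j+\beta).
\end{equation}

\subsection{Normal hyperbolicity}\label{NH}

Let $\Phi^t$ be a $C^s$ flow, or the iterates of a $C^s$ diffeomorphism, with $s\ge1$. Let $\cM$ be a closed invariant $C^s$ submanifold. It is \emph{$s$-normally hyperbolic} if the ambient tangent bundle along $\cM$ has a continuous invariant splitting $T\cM\oplus E^-\oplus E^+$ such that, for some $T>0$,
\begin{equation}\label{nh}
\|D\Phi^T|_{E^-_x}\|<\smin(D\Phi^T|_{T_x\cM})^k,\qquad
\smin(D\Phi^T|_{E^+_x})>\|D\Phi^T|_{T_x\cM}\|^k
\end{equation}
for all $x\in\cM$ and $k=0,\dots,s$. Here $\smin$ is the smallest singular value. If $E^+=0$, we call $\cM$ \emph{$s$-normally attracting}. It is then asymptotically stable. We use three standard facts.

\begin{enumerate}[(N1)]
\item \emph{Nesting.} Suppose that $\cM_1$ is $s$-normally hyperbolic, and that $\cM_2\subset\cM_1$ is $s$-normally hyperbolic for the flow on $\cM_1$. Then $\cM_2$ is $s$-normally hyperbolic in the ambient space. Indeed, add the two normal bundles and take $T$ large. Restriction from $T\cM_1$ to $T\cM_2$ only improves \eqref{nh}.

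\item \emph{Persistence} \cite{Fen71}, \cite[theorem 4.1]{HPS77}. An $s$-normally hyperbolic manifold $\cM$ of a diffeomorphism has a neighborhood with the following property. For every sufficiently $C^s$-close diffeomorphism, the maximal invariant subset of that neighborhood is an $s$-normally hyperbolic manifold, with the same dimensions of $E^\pm$. It converges to $\cM$ in $C^s$ as the perturbation tends to zero.

\item \emph{Slow manifolds} \cite[theorem 9.1]{Fen79}. Let $F_\mu=F^0+\mu F^1+O(\mu^2)$ be a smooth family of vector fields. Let $\cZ$ be a closed manifold of equilibria of $F^0$, at each of which $DF^0$ has exactly $\dim\cZ$ eigenvalues on the imaginary axis. Fix $s$. For small $\mu>0$, the manifold $\cZ$ persists as an $(s+1)$-normally hyperbolic manifold of $F_\mu$. In graph coordinates over $\cZ$, the restriction of $\mu^{-1}F_\mu$ to it converges in $C^s$ to $\Pi F^1$, as $\mu\to0$. Here $\Pi$ projects onto $T\cZ$ along the range of $DF^0$.
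\end{enumerate}

\subsection{Realization of vector fields}\label{Real}

Let $X$ be a smooth vector field on a closed manifold $M$. Let $r\ge1$, $\delta>0$ and $m\ge0$. An \emph{$(r,\delta)$-realization of $X$ over $\T^m$}, by a vector field $F$, is a $C^{r+1}$ embedding $\iota$ of $M\times\T^m$ into the phase space of $F$ whose image is invariant and which satisfies
\begin{equation}\label{real}
\iota^*F=(0,\Omega)+\lambda\big((X,0)+g\big),\qquad \|g\|_{C^r}<\delta .
\end{equation}
Here $\lambda>0$ and $\Omega\in\R^m$ are constants, and $g$ is a vector field on $M\times\T^m$. Thus $F$ runs the dynamics of $X$ on the time scale $1/\lambda$, next to a rotation of $\T^m$. The error is small relative to $\lambda$, however fast that rotation may be. We call the realization \emph{hyperbolic}, or \emph{attracting}, if its image is $(r+1)$-normally hyperbolic, or $(r+1)$-normally attracting, respectively.

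\subsection{Outline}\label{Out}

Section \ref{Main} states the results. In section \ref{Rot} we show that realizations persist, uniformly in the rotation speed, and can be composed. The construction then has two halves. Section \ref{Net} realizes $X$ in an auxiliary network with freely adjustable directed links. Sections \ref{Avg} and \ref{Clock} realize every such network in the all-to-all cluster system \eqref{clu}. Section \ref{Proof} proves theorem \ref{thmU} and its corollaries, and section \ref{Near} proves theorem \ref{thmI}. We discuss related work, and the limits of the method, in section \ref{Disc}.

\section{Main results}\label{Main}

In this section $K=1$. The smooth vector field $X$ on the closed manifold $M$ is arbitrary, and so are $r\ge1$ and $\delta>0$.

\begin{thm}[Universality]\label{thmU}
Let $|\beta|<\pi/2$. There is an $N_0$ such that, for every $N\ge N_0$, the following holds on a nonempty open set of frequency vectors $\omega\in\R^N$.

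The flow of \eqref{kur} on $\T^{N-1}$ has a normally attracting invariant $C^{r+1}$ manifold $\cM\cong M\times\bS^1$. In suitable coordinates $(p,\varphi)$ on $\cM$, it reads
\begin{equation}\label{flowM}
\begin{aligned}
\dot p&=\lambda\big(X(p)+g_1(p,\varphi)\big),\\
\dot\varphi&=\Omega+\lambda\,g_2(p,\varphi),
\end{aligned}
\end{equation}
with $\|(g_1,g_2)\|_{C^r}<\delta$ and constants $0<\lambda<\delta\,\Omega$. Moreover, $R>1-\delta$ on $\cM$.
\end{thm}

In particular, an order parameter close to one places no restriction on the dynamics. In our construction, a small minority of the oscillators sustains the dynamics of $X$ forever, while a large majority stays synchronized.

\begin{rem}[The circle is necessary]\label{remS1}
Let $\beta=0$, and let $\bar\omega$ be the mean frequency. The function
\[
V=\sum_j(\omega_j-\bar\omega)\vth_j+\tfrac1{2N}\sum_{j,k}\cos(\vth_k-\vth_j)
\]
is defined on the universal cover of $\T^{N-1}$, and increases strictly along nonstationary orbits. Hence no nonstationary periodic orbit is contractible in $\T^{N-1}$. A vector field on the 2-sphere with a hyperbolic limit cycle therefore has no realization over $\T^0$, for small $\delta$. In this sense, the factor $\bS^1$ cannot be dropped from theorem \ref{thmU}.
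\end{rem}

We single out two consequences. Both hold for every $|\beta|<\pi/2$, and thus for the classical model.

\begin{cor}[Robust chaotic attractors]\label{corChaos}
Let $\ell\ge1$. For every sufficiently large $N$, there is a nonempty open set of frequencies for which \eqref{kur} has a compact, asymptotically stable invariant manifold with the following property. Every orbit in an open neighborhood of it has at least $\ell$ positive Lyapunov exponents. More precisely, each such orbit has an $\ell$-dimensional space of tangent vectors which all grow at a uniform exponential rate.
\end{cor}

Chaos is therefore observable. It occurs on an open set of initial conditions, and for an open set of parameters. The second consequence contrasts with the single, explicit connection graph which \cite{DFL25} find for identical frequencies.

\begin{cor}[Arbitrary connection graphs]\label{corGraph}
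Let $X$ be a Morse--Smale gradient field, and let $\delta$ be small. Then the flow on $\cM$ in theorem \ref{thmU} is Morse--Smale. Its recurrent set consists of finitely many hyperbolic periodic orbits, one for each equilibrium of $X$. This bijection preserves Morse indices and heteroclinicity. Hence the connection graph on $\cM$ is that of $X$.
\end{cor}

Here the Morse index of a periodic orbit counts its unstable Floquet multipliers. For example, arbitrarily many stable periodic orbits can coexist.

The structural stability theorem of \cite{DFL25} excludes a neighborhood of the equilibrium set $\{R=0\}$. Our second theorem shows what happens there. Note that $N$ remains fixed, while the detuning tends to zero.

\begin{thm}[Universality at nearly identical frequencies]\label{thmI}
Let $\beta=0$. For every sufficiently large $N$, there is an $\hat\omega\in\R^N$ with the following property. For all sufficiently small $\tau>0$, the flow of \eqref{kur} on $\T^N$, with frequencies $\omega=\tau\hat\omega$, has an $(r,\delta)$-realization of $X$ over $\T^3$. On its image, $R$ tends to zero uniformly as $\tau\to0$.
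\end{thm}

For small $\tau$, almost every solution phase-locks \cite{HaRy20}. In general, the manifolds of theorem \ref{thmI} therefore cannot be attracting. Ours are normally hyperbolic within a cluster torus, with two unstable directions.

\section{Persistence under fast rotation}\label{Rot}

\begin{lem}[Uniform persistence]\label{lemRot}
Let $\cY$ be a closed manifold. Let $F$ be a smooth vector field on $\cY\times\T^m$ which does not depend on $\varphi\in\T^m$. Assume that $F$ has a hyperbolic $(r,\delta)$-realization of $X$ over $\T^{m_0}\times\T^m$, of the product form $\iota\times\id$ with $\iota\colon M\times\T^{m_0}\to\cY$.

Then there is a $\delta'>0$ such that
\begin{equation}\label{pert}
(0,\Omega')+F+G
\end{equation}
has a hyperbolic $(r,\delta)$-realization of $X$, for all $\Omega'\in\R^m$ and all vector fields $G$ with $\|G\|_{C^{r+1}}<\delta'$. The constant $\lambda$ and the dimensions of $E^\pm$ are unchanged, and $\Omega'$ is added to the last $m$ components of $\Omega$. The embedding tends to $\iota\times\id$ as $G\to0$, uniformly in $\Omega'$.
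\end{lem}

For $m=0$, the lemma says that hyperbolic realization is an open property.

\begin{proof}[\textbf{Proof}]
Let $G_i\to0$ in $C^{r+1}$, and let $\Omega_i'$ be arbitrary. It suffices to prove the claims along a subsequence, for large $i$. We may therefore assume $\Omega_i'\to b$ in $\T^m$. Write $\Theta_b$ for the translation of $\varphi$ by $b$, and $\Phi^t$ for the flow of $F$.

In the frame which rotates with $\Omega_i'$, the field \eqref{pert} becomes $F$ plus a time-dependent translate of $G_i$. Translation does not change the $C^{r+1}$ norm. Hence the time-one maps $\Psi_i$ of \eqref{pert} converge to $\Theta_b\circ\Phi^1$ in $C^{r+1}$. Translations are isometries which commute with $\Phi^t$ and preserve the image $\cM$ of $\iota\times\id$. Thus $\cM$ is $(r+1)$-normally hyperbolic for $\Theta_b\circ\Phi^1$.

By (N2), the maps $\Psi_i$ have normally hyperbolic manifolds $\cM_i\to\cM$. For small $|t|$, the time-$t$ image of $\cM_i$ under \eqref{pert} is $\Psi_i$-invariant and stays in the neighborhood of (N2). By maximality it is contained in $\cM_i$. So $\cM_i$ is invariant under the flow.

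Let $\pi$ be a $C^{r+1}$ tubular retraction onto the image of $\iota$, followed by $\iota^{-1}$. Put $\hat\pi=\pi\times\id$. For large $i$, the restriction of $\hat\pi$ to $\cM_i$ is a diffeomorphism. Its inverse $\iota_i$ tends to $\iota\times\id$ in $C^{r+1}$. Since $D\hat\pi$ maps $(0,\Omega_i')$ to itself, the pullback of \eqref{pert} by $\iota_i$ equals
\[
(0,\Omega_i')+\big(D\hat\pi\cdot(F+G_i)\big)\circ\iota_i .
\]
The second term converges to $(\iota\times\id)^*F$ in $C^r$. The inequality in \eqref{real} is strict, so it holds for large $i$.
\end{proof}

\begin{cor}[Transitivity]\label{corTrans}
Let the smooth field $F$, on a closed manifold, have a hyperbolic $(r,\delta)$-realization of $X$ over $\T^{m_0}$, with constant $\lambda_F$. Then there is a $\delta'>0$ with the following property. Suppose that $H$ has a hyperbolic $(r+1,\delta')$-realization of $F$ over $\T^m$, with constants $\lambda_H,\Omega_H$. Then $H$ has a hyperbolic $(r,\delta)$-realization of $X$ over $\T^{m_0+m}$, inside the image of the given one. It has $\lambda=\lambda_F\lambda_H$, and the last $m$ components of $\Omega$ are $\Omega_H$. If both given realizations are attracting, so is this one.
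\end{cor}

\begin{proof}[\textbf{Proof}]
The pullback of $H/\lambda_H$ has the form $(0,\Omega_H/\lambda_H)+(F,0)+g$, with $\|g\|_{C^{r+1}}<\delta'$. Apply lemma \ref{lemRot} to $(F,0)$, and then (N1).
\end{proof}

\section{Doubling networks}\label{Net}

A \emph{doubling network} is a vector field $\dot u=P(u)$ on a torus $\T^{\cW}$, with finite node set $\cW$, of the form
\begin{equation}\label{net}
\dot u_j=\sum_{k\in\cW\setminus\{j\}}\Re\big(W_{jk}\,e^{\mi(2u_k-u_j)}\big),\qquad j\in\cW .
\end{equation}
The link coefficients $W_{jk}\in\C$ are arbitrary. In particular, $W_{jk}$ and $W_{kj}$ are unrelated.

\begin{prop}[Doubling networks are universal]\label{propNet}
For all $X$, $r$ and $\delta$, some doubling network has an attracting $(r,\delta)$-realization of $X$ over $\T^0$.
\end{prop}

\begin{proof}[\textbf{Proof}]
We proceed in three steps.

\emph{Step 1: Embedding.} For some $d$, embed $M$ in the interior of the cube $Q=[-\frac14,\frac14]^d\subset\T^d$. Identify a tubular neighborhood of $M$ with a neighborhood of the zero section in the normal bundle. There, let $\tilde X$ be the horizontal lift of $X$ by a metric connection, minus $\Lambda$ times the radial field of the fibres. Extend $\tilde X$ smoothly to $\T^d$. Its flow contracts the fibres by $e^{-\Lambda t}$. For large $\Lambda$, the manifold $M$ is therefore $(r+1)$-normally attracting.

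Now apply lemma \ref{lemRot} with $m=0$. Only the values of the vector field near $M$ matter. Hence every smooth field $Y$ on $\T^d$ which is sufficiently close to $\tilde X$ in $C^{r+1}(Q)$ has an attracting $(r,\delta)$-realization of $X$ over $\T^0$.

\emph{Step 2: Approximation.} For $\xi\in\T^d$, put $\zeta_i=e^{2\mi\xi_i}$. For $c\in\C^d$ with $\sum_i|c_i|<1$, define
\begin{equation}\label{Gamma}
z_c(\xi):=\arg(1+c\cdot\zeta),\qquad
\Gamma_c:=e^{2\mi z_c}=\frac{1+c\cdot\zeta}{1+\bar c\cdot\bar\zeta}\,,
\end{equation}
where $c\cdot\zeta=\sum_ic_i\zeta_i$. We claim that the complex span of the functions $\Gamma_c$ is dense in $C^{r+1}(Q,\C)$.

Indeed, the closed span contains all derivatives of $\Gamma_c$ with respect to $\Re c$ and $\Im c$, at $c=0$. In particular it contains
\[
\partial_{\bar c}^{\,n}\Gamma_c\big|_{c=0}=(-1)^{|n|}\,|n|!\;\bar\zeta^{\,n}
\]
for every multi-index $n$. So it contains the algebra of all polynomials in $\bar\zeta$. On $Q$ we have $|\bar\zeta_i-1|\le\frac12$ and $\xi_i=\frac\mi2\log\bar\zeta_i$. The Taylor series of the logarithm at $1$ converges there, with all derivatives. The closure of the algebra therefore contains each $\xi_i$, and hence all polynomials in $\xi$. These are dense, which proves the claim.

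We apply the claim to the functions $e^{\mi\xi_i}\tilde X_i$. This gives $c^1,\dots,c^q$ and $A_{in}\in\C$ such that
\begin{equation}\label{Y}
Y_i(\xi):=\sum_{n=1}^q\Re\big(A_{in}\,\Gamma_{c^n}(\xi)\,e^{-\mi\xi_i}\big),\qquad i=1,\dots,d,
\end{equation}
is as close to $\tilde X$ as step 1 requires.

\emph{Step 3: The network.} Consider nodes $v_1,v_2,z_1,\dots,z_q,\xi_1,\dots,\xi_d$ with
\begin{equation}\label{layers}
\begin{aligned}
\dot v_1&=\sin(v_1-2v_2),\qquad \dot v_2=2\sin(2v_1-v_2),\\
\dot z_n&=\Im\Big(e^{-\mi z_n}\big(e^{2\mi v_1}+\textstyle\sum_ic^n_i\,e^{2\mi\xi_i}\big)\Big),\\
\dot\xi_i&=\mu\,\textstyle\sum_n\Re\big(A_{in}\,e^{\mi(2z_n-\xi_i)}\big).
\end{aligned}
\end{equation}
This is a doubling network. At $\mu=0$, the torus $\{v=0,\ z_n=z_{c^n}(\xi)\}$ consists of equilibria. The linearization in the variables $(v,z)$ is block triangular. Its $v$-block
$\left(\begin{smallmatrix}1&-2\\4&-2\end{smallmatrix}\right)$
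has trace $-1$ and determinant $6$. Its other diagonal entries are $-|1+c^n\cdot\zeta|<0$. So all normal eigenvalues have negative real part.

The reduced field in (N3) is $Y$. As $\mu\to0$, the network \eqref{layers} therefore has attracting realizations of $Y$ over $\T^0$, of arbitrary accuracy and order. Corollary \ref{corTrans} completes the proof.
\end{proof}

\section{Averaging and arithmetic progressions}\label{Avg}

From now on, the label set $S$ is a finite set of \emph{integers}, and cluster $j$ has frequency close to $j$. We consider weak coupling:
\begin{equation}\label{weak}
\dot x_j=j+\eps\sum_{k\in S\setminus\{j\}}\alpha_k\sin(x_k-x_j+\beta)+\eps^2\nu_j' .
\end{equation}
This is the cluster system \eqref{clu}, with $a_j=\eps\alpha_j>0$ and $\omega_j=j-\eps\alpha_j\sin\beta+\eps^2\nu_j'$. Write $\mathbf n=(j)_{j\in S}$. The \emph{resonant field} of $(S,\alpha,\nu)$ is
\begin{equation}\label{F}
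F_j(y):=\nu_j+\sum_{\substack{k\in S\setminus\{j\}\\ l:=2k-j\,\in S}}\frac{\alpha_k\alpha_l}{2(j-k)}\,\cos(2y_k-y_j-y_l).
\end{equation}
It is invariant under translations along $\mathbf 1$ and along $\mathbf n$.

Each term of \eqref{F} belongs to a three-term arithmetic progression $j,k,l$ in $S$. \emph{A progression acts on its two ends, but not on its middle.} This asymmetry will produce the directed links of \eqref{net}.

\begin{lem}[Normal form]\label{lemNF}
Let $\beta\in\R$. Given $(S,\alpha,\nu)$, there are constants $\nu'_j$ and a smooth family of diffeomorphisms $x=y+O(\eps)$ of $\T^S$, commuting with phase shifts, which transforms \eqref{weak} into
\begin{equation}\label{NF}
\dot y=\mathbf n+\eps^2F(y)+O(\eps^3).
\end{equation}
The remainder is $O(\eps^3)$ in every $C^s$ norm.
\end{lem}

\begin{proof}[\textbf{Proof}]
Write \eqref{weak} as $\dot x=\mathbf n+\eps f(x)+\eps^2\nu'$. Let $\langle\cdot\rangle$ denote the average along the $2\pi$-periodic linear flow of $\mathbf n$. The equation $Dh\,\mathbf n=f$ is solved by
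\[
h_j(y)=-\sum_{l\ne j}\frac{\alpha_l}{l-j}\cos(y_l-y_j+\beta).
\]
Let $\tilde h$ be the trigonometric polynomial of zero average with $D\tilde h\,\mathbf n=Df\,h-\langle Df\,h\rangle$. Substitute $x=y+\eps h(y)+\eps^2\tilde h(y)$ and compare powers of $\eps$. This gives \eqref{NF}, with $\nu'+\langle Df\,h\rangle$ in place of $F$. It remains to average
\[
(Df\,h)_j=\sum_{k\ne j}\alpha_k\cos(y_k-y_j+\beta)\,(h_k-h_j).
\]

The terms with $-h_j$ contribute
\[
\sum_{k\ne j}\sum_{l\ne j}\frac{\alpha_k\alpha_l}{2(l-j)}\big[\cos(y_k-y_l)+\cos(y_k+y_l-2y_j+2\beta)\big].
\]
The first cosine survives averaging only for $k=l$, where it is constant. The second survives only for $k+l=2j$. In that case $l-j=-(k-j)$, so the terms $(k,l)$ and $(l,k)$ cancel.

The terms with $h_k$ contribute
\[
\sum_{k\ne j}\sum_{l\ne k}\frac{\alpha_k\alpha_l}{2(k-l)}\big[\cos(y_l-y_j+2\beta)+\cos(2y_k-y_j-y_l)\big].
\]
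The first cosine survives only for $l=j$, where it is constant. The second survives only for $l=2k-j$, and then $k-l=j-k$. This yields the sum in \eqref{F}. We choose $\nu_j'$ such that all constants add up to $\nu_j$.
\end{proof}

Note that the resonant field does not depend on the lag $\beta$. The lag only matters for the stability of the clusters.

\begin{lem}[Clusters are attracting]\label{lemClu}
Let $|\beta|<\pi/2$, and fix $(S,\alpha,\nu')$ and $s$. For small $\eps>0$, there is a $T>0$ such that the flow $\Phi^t$ of \eqref{weak} and the normal rates \eqref{rho} satisfy
\begin{equation}\label{dom}
\exp\int_0^T\rho_j(\Phi^tx)\,dt<\smin\big(D\Phi^T(x)\big)^k
\end{equation}
for all $x\in\T^S$, $j\in S$ and $k=0,\dots,s$. The same holds on the quotient by phase shifts.
\end{lem}

\begin{proof}[\textbf{Proof}]
Along solutions, $\dot x_l-\dot x_j=l-j+O(\eps)$. Therefore
\[
\rho_j=-\eps\alpha_j\cos\beta-\eps\,\frac d{dt}\sum_{l\ne j}\frac{\alpha_l}{l-j}\sin(x_l-x_j+\beta)+O(\eps^2).
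\]
So the left side of \eqref{dom} is at most $C\exp\big((-\eps\alpha_j\cos\beta+C\eps^2)T\big)$. The vector field \eqref{NF} has derivative $O(\eps^2)$. Hence $\smin(D\Phi^T)\ge C^{-1}e^{-C\eps^2T}$, also on the quotient. Choose first $\eps$ small, and then $T$ large.
\end{proof}

\section{Clocks and programs}\label{Clock}

We now build a given doubling network \eqref{net} into the resonant field \eqref{F}. There are three kinds of clusters. The \emph{workers} $j\in\cW$ play the nodes of the network. For each link from $k$ to $j$ there is a \emph{program cluster} at frequency $2k-j$. Its weight and phase encode $W_{jk}$. Finally, a \emph{bank} of auxiliary clusters holds the program phases in place.

\subsection{The frequencies}

Suppose that the network has $q\ge2$ nodes. We label them by
\[
\cW:=\{10^q+10^i\mid i=1,\dots,q\},\qquad\text{and put}\qquad
\cP:=\{2k-j\mid j,k\in\cW,\ j\ne k\}.
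\]
These are positive integers. Let $L$ be the largest of them. Define the bank and the full label set by
\begin{equation}\label{bank}
\cB:=\{12L,12L+1,\dots,18L\}\cup\{10L\}\cup\{20L-t\mid t\in\cP\},\qquad
S:=\cW\cup\cP\cup\cB .
\end{equation}

\begin{lem}[No unwanted progressions]\label{lemAP}
The numbers $2k-j$, for $j\ne k$ in $\cW$, are pairwise distinct and do not lie in $\cW$. Up to reversal, the nonconstant three-term progressions in $S$ which are not contained in $\cB$ are exactly
\begin{enumerate}[(i)]
\item $(j,\,k,\,2k-j)$, for $j\ne k$ in $\cW$;
\item $(t,\,10L,\,20L-t)$, for $t\in\cP$.
\end{enumerate}
\end{lem}

\begin{proof}[\textbf{Proof}]
Consider a relation $\sum_{j\in\cW}c_j\,j=0$ with integers $|c_j|\le9$ and $\sum c_j=0$. By decimal expansion, all $c_j$ vanish. Equalities and progressions in $\cW\cup\cP$ are relations of this kind. We may therefore replace each $j\in\cW$ by a basis vector $e_j$ of $\Z^{\cW}$. Then $\cW\cup\cP$ becomes the family of all $2e_k-e_j$, including $k=j$. These vectors are distinct, and $2e_k-e_j\equiv e_j$ modulo $2$.

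The two ends of a progression agree modulo $2$. So they are $2e_k-e_j$ and $2e_l-e_j$, with $k\ne l$. Their midpoint $e_k+e_l-e_j$ must agree with a single basis vector modulo $2$. This forces $j\in\{k,l\}$, which is case (i).

Next, $\cW\cup\cP\subset[1,L]$ and $\cB\subset[10L,20L-1]$. A progression which meets both sets must therefore have exactly one term $t\le L$, at an end. Its middle is at most $10.5L$, and hence equals $10L$. Its other end $20L-t\ge19L$ lies in $\cB$ only if $t\in\cP$. This is case (ii).
\end{proof}

\subsection{Stable clocks}

Let $S'\subset\Z$ be finite and contain two consecutive integers. Choose weights $\alpha_j>0$ and phases $y_j^*$ for $j\in S'$. Let $F$ be the resonant field \eqref{F} on $S'$, with $\nu$ chosen such that $F(y^*)=0$. The kernel of $DF(y^*)$ always contains $\mathbf 1$ and $\mathbf n$. We call $(S',\alpha,y^*)$ a \emph{clock} if, apart from these two zero eigenvalues, all eigenvalues of $DF(y^*)$ have negative real part. This is an open condition on $(\alpha,y^*)$.

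\begin{lem}[Programmable clocks]\label{lemClock}
Let numbers $b_t>0$ and phases $\gamma_t$ be given for $t\in\cP$, and let $\delta>0$. Then there are a clock $(\cP\cup\cB,\alpha,y^*)$ and a $\kappa>0$ such that
\[
\alpha_t=\kappa\,b_t\quad\text{and}\quad|y_t^*-\gamma_t|<\delta\qquad\text{for all } t\in\cP .
\]
Moreover, cluster $12L$ carries more than the fraction $1-\delta$ of the total weight.
\end{lem}

\begin{proof}[\textbf{Proof}]
We first describe how to \emph{extend} a clock on $S'$ by one new label $m\notin S'$. Assume that $m$ is an end of at least one progression whose other two terms lie in $S'$. At $\alpha_m=0$, the old components of $F$ do not depend on $y_m$. The new component at the old phases is $\nu_m+\Re(B_me^{-\mi y_m})$, where
\begin{equation}\label{Bm}
B_m=\sum_{k,\;l=2k-m\,\in S'}\frac{\alpha_k\alpha_l}{2(m-k)}\,e^{\mi(2y_k^*-y_l^*)} .
\end{equation}
The Jacobian is block triangular, and its only new eigenvalue is
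\begin{equation}\label{eig}
\Im\big(B_me^{-\mi y_m^*}\big).
\end{equation}
Different terms of \eqref{Bm} carry different monomials $\alpha_k\alpha_l$. After an arbitrarily small change of the old weights, we may therefore assume $B_m\ne0$. Then \eqref{eig} is negative for $y_m^*$ in an open half circle. For any such $y_m^*$, and all small $\alpha_m>0$, we obtain a clock on $S'\cup\{m\}$.

We start from $S'=\{12L,12L+1\}$. Here $F$ is constant, so any weights and phases define a clock. Take $\alpha_{12L}=1$, and choose all further weights so small that their sum is negligible compared to $\delta$. We extend, one label at a time:
\begin{itemize}
\item by $m=12L+2,\dots,18L$, using the progressions $(m,\,m-1,\,m-2)$;
\item by $m=10L$, using $(10L,\,14L,\,18L)$;
\item by $m=20L-t$ for $t\in\cP$, using $(20L-t,\,16L,\,12L+t)$.
\end{itemize}
In the last group of steps, we also require
\begin{equation}\label{half}
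\sin\big(2y^*_{10L}-y^*_{20L-t}-\gamma_t\big)>0 .
\end{equation}
This confines $y^*_{20L-t}$ to a second open half circle. Two open half circles intersect unless they are exactly opposite. In that exceptional case, we change $\gamma_t$ by less than $\delta$. We now have a clock on $\cB$.

Finally, we add all $t\in\cP$ at once, with $\alpha_t=\kappa b_t$ and $y_t^*=\gamma_t$. At $\kappa=0$, the Jacobian is again block triangular, with new eigenvalues \eqref{eig}. By lemma \ref{lemAP}, the sum $B_t$ has the single term $k=10L$, $l=20L-t$. Its real coefficient is negative, because $t<10L$. By \eqref{half}, all new eigenvalues are negative. Any small $\kappa>0$ gives the required clock.
\end{proof}

\subsection{Realization of networks by clusters}

\begin{prop}[Cluster systems contain all doubling networks]\label{propClu}
Let $P$ be a doubling network, and let $\beta\in\R$, $s\ge1$ and $\delta>0$. There are $(S,\alpha,\nu')$ such that the following holds for all small $\eps>0$.
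\begin{enumerate}[(i)]
\item System \eqref{weak} has an attracting $(s,\delta)$-realization of $P$ over $\T^2$.
\item On the quotient by phase shifts, it has an attracting $(s,\delta)$-realization of $P$ over $\T^1$, with $\Omega=1$ and $\lambda=O(\eps^2)$.
\item One cluster carries more than the fraction $1-\delta$ of the total weight.
\end{enumerate}
\end{prop}

\begin{proof}[\textbf{Proof}]
A small change of the coefficients $W_{jk}$ can be absorbed in the error term of \eqref{real}. We may therefore assume that all $W_{jk}$ are nonzero. For $t=2k-j\in\cP$, define $b_t>0$ and $\gamma_t$ by
\begin{equation}\label{code}
\frac{b_t\,e^{-\mi\gamma_t}}{2(j-k)}=W_{jk} .
\end{equation}
Take the clock of lemma \ref{lemClock}. After another arbitrarily small change of the $W_{jk}$, we have $y^*_t=\gamma_t$. Give every worker $j\in\cW$ the weight $\alpha_j=\mu$ and the constant $\nu_j=0$. Claim (iii) holds for small $\mu$.

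By lemma \ref{lemAP}, the resonant field on $S$ has the form
\[
F=F^0+\mu F^1+\mu^2F^2 .
\]
Here $F^0$ is the field of the clock on $\cP\cup\cB$, extended by zero worker components. The other two terms come from the progressions $(j,k,2k-j)$. The term $F^2$ collects their action on the program ends $2k-j$. The term $F^1$ collects their action on the worker ends $j$. It has worker components only, namely
\begin{equation}\label{F1}
F^1_j=\kappa\sum_{k\in\cW\setminus\{j\}}\frac{b_{2k-j}}{2(j-k)}\cos(2y_k-y_j-y_{2k-j}).
\end{equation}

Introduce coordinates $(u,v,\varphi)$ on $\T^S$, with $\varphi=(\varphi_1,\varphi_2)\in\T^2$, by
\[
\begin{aligned}
y_j&=u_j+\varphi_1+j\varphi_2&&\text{for } j\in\cW,\\
y_j&=y_j^*+v_j+\varphi_1+j\varphi_2&&\text{for } j\in\cP\cup\cB,
\end{aligned}
\]
where $v_{12L}=v_{12L+1}=0$. These are global coordinates, because $12L$ and $12L+1$ are consecutive. We have $\mathbf 1=\partial_{\varphi_1}$ and $\mathbf n=\partial_{\varphi_2}$. In particular, $F$ does not depend on $\varphi$.

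The torus $\cZ=\{v=0\}$ consists of equilibria of $F^0$. By the clock property, all normal eigenvalues have negative real part. The field $F^1$ is tangent to $\cZ$. By \eqref{code} and \eqref{F1}, its restriction to $\cZ$ is
\[
\dot u=\kappa P(u),\qquad\dot\varphi=0 .
\]
We apply (N3). For small $\mu>0$, we obtain an $(s+1)$-normally attracting graph over $\cZ$, on which
\[
(\dot u,\dot\varphi)=\kappa\mu\big((P(u),0)+o(1)\big)\quad\text{in } C^s,\qquad\text{as }\mu\to0 .
\]
By local maximality, the graph is invariant under translations of $\varphi$. It therefore has the form $v=h_\mu(u)$. Fix a small $\mu$. Then $F$ has an attracting $(s,\delta)$-realization of $P$ over $\T^2$, of product form, with $\lambda=\kappa\mu$ and $\Omega=0$.

Now choose $\nu'$ by lemma \ref{lemNF}. After division by $\eps^2$, the normal form \eqref{NF} of \eqref{weak} reads
\[
\eps^{-2}\partial_{\varphi_2}+F+O(\eps).
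\]
For small $\eps$, lemma \ref{lemRot} applies. This proves (i), with $\lambda=\eps^2\kappa\mu$ and $\Omega=(0,1)$. All vector fields and coordinate changes above commute with phase shifts. The same argument, with $\varphi_1$ omitted, therefore proves (ii).
\end{proof}

\section{Universality and its consequences}\label{Proof}

\emph{\textbf{Proof of theorem \ref{thmU}.}}\quad
By proposition \ref{propNet}, some doubling network $P$ has an attracting $(r,\delta)$-realization of $X$ over $\T^0$. Let $\delta'$ be given by corollary \ref{corTrans}. Apply proposition \ref{propClu} to $P$, with $s=r+1$ and accuracy $\min\{\delta',\delta/4\}$.

For small $\eps$, the cluster system \eqref{weak}, modulo phase shifts, then has an attracting $(r,\delta)$-realization of $X$ over $\T^1$. It has $\Omega=1$ and $\lambda=O(\eps^2)$. Fix $\eps$ so small that $\lambda<\delta$, and that \eqref{dom} holds for $s=r+1$.

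Put $K=\sum_ja_j$. For large $N$, choose cluster sizes $N_j\ge1$ with sum $N$ such that $KN_j/N\to a_j$, as $N\to\infty$. We replace the weights $a_j$ by $KN_j/N$, and keep the frequencies. For all large $N$, the realization persists, by lemma \ref{lemRot} with $m=0$. The strict inequalities \eqref{dom} persist as well, by continuity at the fixed time $T$.

The cluster system is now the restriction of \eqref{kur} to a cluster torus. By \eqref{rho} and \eqref{dom}, that torus is $(r+1)$-normally attracting in $\T^{N-1}$. By (N1), we have an attracting $(r,\delta)$-realization of $X$ in $\T^{N-1}$. For large $N$, one cluster contains more than the fraction $1-\delta/4$ of all oscillators. Hence $R>1-\delta/2$ on the cluster torus.

Apply lemma \ref{lemRot} once more, with $m=0$. It shows that all these properties, with $R>1-\delta$, persist under any sufficiently small change of the $N$ individual frequencies. Finally, we rescale time to obtain $K=1$. This does not change $\lambda/\Omega$, and proves the theorem. \qed

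\emph{\textbf{Proof of corollary \ref{corChaos}.}}\quad
Let $X$ be the suspension flow of the $\ell$-fold product of a hyperbolic automorphism of $\T^2$. This is an Anosov flow with an unstable bundle of dimension $\ell$. Apply theorem \ref{thmU} with $r=1$.

Pass to the frame which rotates with $\Omega$ in \eqref{flowM}. We see that the time-$1/\lambda$ map on $\cM$ is $O(\delta)$-close in $C^1$ to the product of the time-one map of $X$ with a rotation of $\bS^1$. These products share a strictly invariant, uniformly expanding cone field around the unstable bundle of $X$. For small $\delta$, the time-$1/\lambda$ map on $\cM$ preserves and expands the same cone field.

The flow on $\cM$ therefore has a dominated splitting with an expanding bundle of dimension $\ell$. Add the contracting normal bundle of $\cM$ to the dominated summand. The result is a dominated splitting of the tangent bundle of $\T^{N-1}$ along $\cM$. For a large iterate, its expanding cone field extends to a positively invariant neighborhood of $\cM$. Each cone contains an $\ell$-dimensional subspace, which proves the claim. \qed

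\emph{\textbf{Proof of corollary \ref{corGraph}.}}\quad
For small $\delta$, we may use $\varphi$ as time in \eqref{flowM}. Then
\[
\frac{dp}{d\varphi}=\frac\lambda\Omega\,\big(X(p)+\tilde g(p,\varphi)\big),\qquad\|\tilde g\|_{C^1}=O(\delta).
\]
Let $\Psi\colon M\to M$ be the return map to $\varphi=0$. It moves points by $O(\delta)$. Since $\lambda/\Omega<\delta$, there is an integer $n$ with $|2\pi n\lambda/\Omega-1|<2\pi\delta$. Then $\Psi^n$ is $O(\delta)$-close in $C^1$ to the time-one map of $X$.

That time-one map is a Morse--Smale diffeomorphism whose only nonwandering points are the equilibria of $X$. Morse--Smale diffeomorphisms form a $C^1$-open set and are structurally stable, by a conjugacy near the identity \cite{PaSm70}. So $\Psi^n$ is Morse--Smale. Its nonwandering set consists of one hyperbolic fixed point near each equilibrium of $X$, with the same indices and the same heteroclinic relations.

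The map $\Psi$ commutes with $\Psi^n$, and hence permutes these fixed points. Because it moves points by only $O(\delta)$, it fixes each of them. Their stable and unstable manifolds under $\Psi$ and under $\Psi^n$ coincide. This proves the claims for the flow on $\cM$. The directions normal to $\cM$ only add stable Floquet multipliers. \qed

\section{Nearly identical frequencies}\label{Near}

Strong coupling forces solutions which stay near $R=0$ to keep their mean field almost zero. We use three heavy clusters, at the vertices of an equilateral triangle, to cancel the mean field of many light clusters. What remains is a coupling among the light clusters with lag $-\pi/2$. That lag is covered by proposition \ref{propClu}.

\emph{\textbf{Proof of theorem \ref{thmI}.}}\quad
By propositions \ref{propNet} and \ref{propClu}(i), and corollary \ref{corTrans}, there is a cluster system
\begin{equation}\label{H}
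\dot x_j=H_j(x):=\omega_j+\sum_{k\in S}b_k\sin(x_k-x_j-\pi/2),\qquad j\in S,
\end{equation}
with $b_k>0$, which has an attracting $(r,\delta)$-realization of $X$ over $\T^2$. Let $\delta'$ be given by corollary \ref{corTrans}, applied to $H$. It suffices to construct hyperbolic $(r+1,\delta')$-realizations of $H$ over $\T^1$.

\emph{Step 1: The cluster system.} Let $\eta>0$ be small. Give each \emph{light} cluster $j\in S$ the weight $a_j=\frac32\eta\,b_j$ and the frequency $\tau\omega_j$. Add three \emph{heavy} clusters with phases $\xi_0,\xi_1,\xi_2$, weights $1$, and frequencies $-\tau/\eta$. We write $w$ for the vector of all phases and $\tau\hat\omega$ for the vector of all frequencies. In the remainder of the proof, the index $i$ runs over all clusters. Put
\[
A=\sum_ia_i,\qquad Z=\sum_ia_ie^{\mi w_i},\qquad Z_2=\sum_ia_ie^{2\mi w_i}.
\]
The cluster system \eqref{clu} with $\beta=0$ reads
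\begin{equation}\label{strong}
\dot w_i=\Im\big(Ze^{-\mi w_i}\big)+\tau\hat\omega_i .
\end{equation}

\emph{Step 2: The manifold of equilibria.} At $\tau=0$, all points with $Z=0$ are equilibria. Write $\xi_n=\chi+2\pi n/3+\varrho_n$, with $\varrho_0+\varrho_1+\varrho_2=0$. The linear map $\varrho\mapsto\sum_n\varrho_ne^{2\pi\mi n/3}$ is an isomorphism from this plane onto $\C$. By the implicit function theorem, $\{Z=0\}$ contains a graph $\cZ$ over $(x,\chi)\in\T^S\times\T^1$, with $\varrho=O(\eta)$. On $\cZ$,
\begin{equation}\label{small}
A=3+O(\eta),\qquad Z_2=O(\eta),\qquad\sum_ne^{\mi\xi_n}=O(\eta).
\end{equation}
All these estimates hold in every $C^s$ norm.

At $\tau=0$ we have $\dot Z=\frac12(AZ-Z_2\bar Z)$. The two normal eigenvalues of $\cZ$ are therefore $\frac12(A\pm|Z_2|)$, which are positive. The range of the linearization consists of the vectors $\big(\Im(\Lambda e^{-\mi w_i})\big)_i$, with $\Lambda\in\C$.

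\emph{Step 3: The reduced flow.} We apply (N3), with $\mu=\tau$. The reduced field on $\cZ$ is
\[
w_i'=\hat\omega_i+\Im\big(\Lambda e^{-\mi w_i}\big),
\]
where $\Lambda$ is determined by the tangency condition $Z'=0$. Explicitly,
\[
\tfrac12\big(A\Lambda-Z_2\bar\Lambda\big)=-\mi\sum_ia_i\hat\omega_ie^{\mi w_i}.
\]
Because $Z=0$, we may add $1/\eta$ to every $\hat\omega_i$ on the right. The heavy terms then vanish, and the right side becomes
\[
-\tfrac32\,\mi\sum_{k\in S}b_k(1+\eta\,\omega_k)\,e^{\mi x_k}.
\]
By \eqref{small}, we conclude $\Lambda=-\mi\sum_{k\in S}b_ke^{\mi x_k}+O(\eta)$. The derivative $\chi'$ is the mean of the three $\xi_n'$. Using \eqref{H} and \eqref{small} again, we obtain
\begin{equation}\label{red}
x'=H(x)+O(\eta),\qquad\chi'=-1/\eta+O(\eta).
\end{equation}
Fix $\eta$ so small that the error in \eqref{red} has $C^{r+1}$ norm less than $\delta'/2$.

\emph{Step 4: Conclusion.} Put $K=A$. For large $N$, approximate the weights by $KN_i/N$, as in section \ref{Proof}. The graph $\cZ$, its normal eigenvalues and its reduced field depend smoothly on the weights. For all large $N$, the error in \eqref{red} therefore remains below $\delta'/2$.

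Fix such an $N$. By (N3), for all small $\tau>0$, system \eqref{strong} has a hyperbolic $(r+1,\delta')$-realization of $H$ over $\T^1$, with $\lambda=\tau$ and $\Omega=-\tau/\eta$. Corollary \ref{corTrans} gives an $(r,\delta)$-realization of $X$ over $\T^3$ in the cluster torus, and hence in $\T^N$. Its image lies in the slow manifold, which tends to $\cZ$ as $\tau\to0$. Thus $R=|Z|/A\to0$. Rescaling time to $K=1$ proves the theorem. \qed

\section{Discussion}\label{Disc}

\subsection{Comparison with earlier work}

The realization of vector fields on invariant manifolds is an established way to show that a class of equations admits no simple global theory. See Fiedler and Pol\'a\v cik \cite{FiPo90} and Vakulenko \cite{Vak00} for parabolic equations, Funahashi and Nakamura \cite{FuNa93} for recurrent neural networks, Tao \cite{Tao17} for potential wells, and Torres de Lizaur \cite{TdL22} for the Euler equations. In these settings one is free to choose functions, a Riemannian metric, or a full matrix of connections.

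Section \ref{Net} belongs to this tradition. The embedding of $X$ on an attracting manifold and the use of a fast hidden layer are standard devices there. Density by differentiation with respect to the weights is a classical argument in approximation theory; see \cite{LLPS93}. What is special about \eqref{kur} is that there are no connections to choose. Sections \ref{Avg} and \ref{Clock} have to create them from the frequencies.

The closest precursor of this idea known to us is due to Hoppensteadt and Izhikevich \cite{HoIz99}. They impose an effective network on globally coupled oscillators through an external quasiperiodic input, which contains the differences of the oscillator frequencies. Our program clusters play the role of that input. They are themselves Kuramoto oscillators, however, in the same autonomous system. They have to be locked at prescribed phases, and they must not create other resonances. This is the purpose of lemmas \ref{lemAP} and \ref{lemClock}. Resonances among three communities of oscillators were studied by Komarov and Pikovsky \cite{KoPi13}. Nijholt et al.\ \cite{NOEKP22} show how pairwise coupling generates effective triplet interactions in normal forms.

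\subsection{Scope and open problems}

Theorems \ref{thmU} and \ref{thmI} delimit the Morse--Smale theory of \cite{DFL25} in both directions. At positive order parameter, it cannot extend to general frequencies. At nearly identical frequencies, it cannot extend to zero order parameter. In either case, the dynamics of any vector field appear once $N$ is large.

These are existence results. We have made no attempt to estimate $N_0$, and our open sets of frequencies are very small. Independent random frequencies with a positive density hit them with positive probability, but we make no claim about typical large populations.

The realization is also approximate. It transfers those properties of $X$ which persist under small, rapidly periodic forcing. In corollary \ref{corChaos}, the fast circle and the flow direction of $X$ both remain neutral. The attractors are therefore partially hyperbolic, and we do not assert uniform hyperbolicity or the existence of physical measures. It remains open whether every diffeomorphism isotopic to the identity can be approximated by a single Poincar\'e return map of \eqref{kur}, on an attracting invariant manifold. This would require locking the fast circle to a slow periodic variable of $X$.

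\end{document}
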